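\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathbf n}
\newcommand{\W}{\mathbf W}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathsf B}
\newcommand{\gh}{\mathfrak g}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\tp}{\tilde\varphi}
\newcommand{\lra}{\leftrightarrow}

\title[Ising surface tension in high dimensions]{On the surface tension of the Ising model in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the surface tension of the nearest-neighbour Ising model on $\Z^d$, $d\geq5$, vanishes at the critical point like $(\beta-\beta_c)^{3/2}$, as predicted by van der Waals theory. In dimension four we obtain the same law up to powers of the logarithm.

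The proof rests on a switching lemma of Lis for the half-sum and half-difference of two spin configurations. It represents the derivative of the surface tension by two disjoint random current clusters that come next to each other. We show that for $d\geq5$ such clusters pay only a bounded price for approaching each other from a distance equal to the inverse magnetization.

The same estimate gives an averaged mean-field bound on truncated correlations below the critical temperature.
\end{abstract}

\maketitle

\section{Introduction}
Below its critical temperature the Ising model has two pure phases, and an interface between them costs a free energy proportional to its area. The coefficient $\tau$ is the surface tension. It is tied to the spontaneous magnetization $m^*$ by two classical inequalities,
\begin{equation}\label{eq:classical}
\tau\leq 2\beta\,(m^*)^2\qquad\text{and}\qquad \frac{d\tau}{d\beta}\geq 2(m^*)^2,
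\end{equation}
due respectively to Bricmont, Lebowitz and Pfister~\cite{BLP}, and to Lebowitz and Pfister~\cite{LP}. The theory of van der Waals, Cahn and Hilliard~\cite{CH} predicts that $\tau$ vanishes like $(\beta-\beta_c)^{\mu}$ with $\mu=3/2$, and this value is expected to be correct in dimensions $d\geq4$ (see also Widom~\cite{Widom}). The analogous predictions are theorems for the susceptibility~\cite{Aiz,AG} and the correlation length~\cite{DCP} on the high temperature side, and for the magnetization~\cite{AF}. We refer to~\cite{ADC,Panis} for other results in these dimensions. For the surface tension, the bounds \eqref{eq:classical} together with~\cite{AF} give $1\leq\mu\leq2$, and we are not aware of any improvement on this. In this article we show that for $d\geq5$ and $\beta$ slightly larger than $\beta_c$,
\[
c\,(\beta-\beta_c)^{3/2}\leq\tau(\beta)\leq C\,(\beta-\beta_c)^{3/2},
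\]
and that for $d=4$ the same holds up to powers of $|\log(\beta-\beta_c)|$.

Both inequalities in \eqref{eq:classical} treat the interface as if it had width one, whereas its width should be of order $1/m^*$. To recover this factor we sample a configuration $\sigma$ without an interface and an independent configuration $\ts$ with an interface, and pass to the spins $\varphi=(\sigma+\ts)/2$ and $\tp=(\sigma-\ts)/2$. These variables go back to the proof of the Lebowitz inequality~\cite{Leb74}. In his study of planar Ashkin--Teller models, Lis~\cite{Lis} extended the switching lemma of Griffiths, Hurst and Sherman~\cite{GHS} to them: a mixed correlation of $\varphi$ and $\tp$ is the weight of those random currents in which the insertions of $\varphi$ are disconnected from the insertions of $\tp$. He combined this with planar topology to make correlations vanish. We use the same identity to bound them from below. In our setting $\langle\varphi_a\tp_b\rangle$ is the weight of the event that $a$ is connected to the top of the system and $b$ to the bottom, by two distinct clusters, and $d\tau/d\beta$ is a sum of such weights over neighbouring $a$ and $b$.

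Our main estimate compares these weights at distance one and at distance $1/m^*$. We run an auxiliary subcritical current from $a$ to $b$. It must enter the cluster of $b$, and at the edge where it first does so the two clusters can be made adjacent. Decomposing at a first intersection, at the price of a bubble diagram, is an idea of Aizenman and Graham~\cite{AG}. Moving a source with the help of an additional current and a second moment bound is inspired by the mixing argument of Aizenman and Duminil-Copin~\cite{ADC}. For the upper bound on $\tau$ we adapt the extrapolation principle of~\cite{AF}, and trade temperature for a magnetic field until the model becomes subcritical.

The comparison also says something about truncated correlations in the plus phase. They are known to decay exponentially at every fixed $\beta>\beta_c$~\cite{DGR}, but that proof does not give the mean-field rate as $\beta\downarrow\beta_c$. We show that for $d\geq 5$ the susceptibility of a slab of width $(\beta-\beta_c)^{-1/2}$ is at most of order $(\beta-\beta_c)^{-1}$ on average over $\beta$. This falls short of determining the exponent of the full low temperature susceptibility.

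The plan of the article is the following. In Sect.~\ref{sec:switch} we recall the switching lemmas and apply them to a graph with two ghost vertices. In Sect.~\ref{sec:long} we prove the comparison between long and short edges on a torus of any dimension. In Sect.~\ref{sec:scale} we list the known estimates for $d\geq4$ that we need, and tune the auxiliary model. Sect.~\ref{sec:tension} contains the main theorem, and Sect.~\ref{sec:trunc} the bound on truncated correlations.

\section{Two ghosts and the switching lemma}\label{sec:switch}
Let $(V,E)$ be a finite graph with coupling constants $J_e\geq0$. The Ising model in a field $h\in\mathbb R^V$ has the partition function
\[
\mathcal Z(h)=\sum_{\sigma\in\{-1,1\}^V}\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big).
\]
We use the Griffiths, FKG and GHS inequalities freely (see e.g.~\cite{FV}). Fix two nonnegative fields $h^+$ and $h^-$. Let $\sigma$ and $\ts$ be independent Ising models in the fields $h^++h^-$ and $h^+-h^-$ respectively, and write $\langle\cdot\rangle$ for their joint expectation. Define
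\[
\varphi=\frac{\sigma+\ts}2,\qquad\tp=\frac{\sigma-\ts}2,\qquad F(a,b)=\langle\varphi_a\tp_b\rangle,\qquad \T=\log\frac{\mathcal Z(h^++h^-)}{\mathcal Z(h^+-h^-)}.
\]
We call $\T$ the \emph{twist free energy}. Note that $F(a,a)=0$, and that exchanging $h^+$ with $h^-$ exchanges the roles of $\varphi$ and $\tp$. Differentiation gives
\begin{equation}\label{eq:deriv}
\frac{\partial\T}{\partial J_{uv}}=2F(u,v)+2F(v,u),\qquad
\frac{\partial\T}{\partial h^+_v}=2\langle\tp_v\rangle,\qquad
\frac{\partial\T}{\partial h^-_v}=2\langle\varphi_v\rangle .
\end{equation}

We now recall the representation from~\cite{Lis} in the case of no four-body interaction. A \emph{current} with \emph{sources} $A$ is a pair $\n=(\omega,\eta)$ with $\eta\subseteq\omega\subseteq E$, such that $A$ is the set of vertices of odd degree in $\eta$. We denote the set of such currents by $\Omega_A$, and put
\[
w(\n)=2^{k(\omega)}\prod_{e\in\eta}\sinh 2J_e\prod_{e\in\omega\setminus\eta}(\cosh2J_e-1),\qquad Z_\emptyset=\sum_{\n\in\Omega_\emptyset}w(\n),
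\]
where $k(\omega)$ is the number of clusters of $(V,\omega)$. Let $\langle\cdot\rangle_0$ be the joint expectation when $h^\pm=0$. The two switching lemmas \cite[Propositions 1 and 3]{Lis} are as follows. For $A,B\subseteq V$,
\begin{equation}\label{eq:S1}
\langle\sigma_A\ts_B\rangle_0=\frac1{Z_\emptyset}\sum_{\n\in\Omega_{A\triangle B}}w(\n)\,\mathbf 1\{\text{each cluster has an even number of points of }B\}.
\end{equation}
For pairwise disjoint sets $A_1,A_2,B_1,B_2$, with $A=A_1\cup A_2$ and $B=B_1\cup B_2$,
\begin{equation}\label{eq:S2}
\langle\varphi_{A_1}\varphi_{A_2}^2\tp_{B_1}\tp_{B_2}^2\rangle_0=\frac1{Z_\emptyset}\sum_{\n\in\Omega_{A_1\cup B_1}}w(\n)\,2^{-k_{A\cup B}(\omega)}\,\mathbf 1\{A\not\lra B\},
\end{equation}
where $k_{A\cup B}(\omega)$ counts the clusters that meet $A\cup B$. A set in the subscript of a spin denotes a product over this set.

For $S\subseteq V$, let $\langle\cdot\rangle^\pm_S$ be the Ising model on $V\setminus S$ in the field $h^\pm$, with the spins in $S$ set to zero. We write $m_S(a)=\langle\sigma_a\rangle_S^+$.

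\begin{lemma}[Cluster decomposition]\label{lem:cluster}
There are nonnegative measures $\mu$ and $\mu_b$, $b\in V$, on the subsets of $V$, such that $\mu$ has mass one, $\mu_b$ has mass $\langle\tp_b\rangle$ and is supported on sets containing $b$, and
\begin{equation}\label{eq:cluster}
\langle\varphi_a\rangle=\sum_S\mu(S)\,m_S(a),\qquad F(a,b)=\sum_S\mu_b(S)\,m_S(a).
\end{equation}
Moreover, for all $a,b,v\in V$,
\begin{equation}\label{eq:move}
\sum_{S\ni v}\mu_b(S)\,m_S(a)\leq\langle\sigma_b\sigma_v\rangle\,F(a,v).
\end{equation}
\end{lemma}

\begin{proof}
Add two vertices $\gh_+$ and $\gh_-$ to the graph, and join $\gh_\pm$ to each $v\in V$ by an edge with coupling $h_v^\pm$. Our measure is the zero-field measure on the enlarged graph conditioned on $\varphi_{\gh_+}=\tp_{\gh_-}=1$. The zero-field measure is invariant under each of the flips $\varphi\mapsto-\varphi$ and $\tp\mapsto-\tp$. Hence
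\[
F(a,b)=\frac{\langle\varphi_a\varphi_{\gh_+}\tp_b\tp_{\gh_-}\rangle_0}{\langle\varphi_{\gh_+}^2\tp^2_{\gh_-}\rangle_0},
\]
and similarly for $\langle\varphi_a\rangle$ and $\langle\tp_b\rangle$. For an event $\mathcal E$, let $\W^A[\mathcal E]$ be the total weight of currents in $\Omega_A$ for which $\mathcal E$ holds and $\gh_+\not\lra\gh_-$, normalized so that $\W^\emptyset$ has mass one. We apply \eqref{eq:S2}, in which the number of clusters meeting $A\cup B$ is two in every case. It shows that $\langle\varphi_a\rangle$ and $\langle\tp_b\rangle$ are the masses of $\W^{a\gh_+}$ and $\W^{b\gh_-}$, and that for $a\neq b$,
\[
F(a,b)=\W^{ab\gh_+\gh_-}[a\lra\gh_+,\ b\lra\gh_-].
\]

Let $\mathcal C_\pm$ be the set of vertices of $V$ connected to $\gh_\pm$, and set $\mu(S)=\W^\emptyset[\mathcal C_-=S]$ and $\mu_b(S)=\W^{b\gh_-}[\mathcal C_-=S]$. A current with $\mathcal C_-=S$ consists of a connected current on $S\cup\{\gh_-\}$ and an arbitrary current on the remaining vertices, and its weight is the product of the two weights. By \eqref{eq:S1}, giving the second current the sources $a$ and $\gh_+$ multiplies its total weight by $m_S(a)$. This proves \eqref{eq:cluster}, and both sides of its second identity vanish when $a=b$.

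The left-hand side of \eqref{eq:move} is the weight of the currents contributing to $F(a,b)$ in which $v\lra\gh_-$. We now decompose according to $\mathcal C_+$ instead, and put $\tilde\mu_a(S)=\W^{a\gh_+}[\mathcal C_+=S]$. Applying \eqref{eq:S1} outside $\mathcal C_+$ with $A=\{b\}\triangle\{v\}$ and $B=\{v,\gh_-\}$, we find that this weight equals
\[
\sum_S\tilde\mu_a(S)\,\langle\sigma_b\sigma_v\rangle_S^-\,\langle\sigma_v\rangle_S^-\leq\langle\sigma_b\sigma_v\rangle\sum_S\tilde\mu_a(S)\,\langle\sigma_v\rangle_S^-=\langle\sigma_b\sigma_v\rangle\,F(a,v).\qedhere
\]
\end{proof}

The consequences below are classical in nature. The last one is the inequality behind the second bound in \eqref{eq:classical}.

\begin{corollary}\label{cor:basic}
The function $\T$ is nonnegative and nondecreasing in $J$, $h^+$ and $h^-$. Moreover,
\begin{align}
0\leq F(a,b)&\leq\min\big\{\langle\sigma_a\rangle\langle\tp_b\rangle,\ \langle\varphi_a\rangle\langle\sigma_b\rangle\big\},\label{eq:Fupper}\\
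\T&\leq2\sum_{x,y\in V}h_x^+h_y^-\langle\sigma_x\sigma_y\rangle_0,\label{eq:linear}\\
F(a,b)&\geq\tfrac12\big(\langle\ts_a\rangle\langle\sigma_b\rangle-\langle\sigma_a\rangle\langle\ts_b\rangle\big).\label{eq:Flower}
\end{align}
\end{corollary}

\begin{proof}
The bounds \eqref{eq:Fupper} follow from \eqref{eq:cluster}, the inequality $0\leq m_S(a)\leq\langle\sigma_a\rangle$, and the symmetry between $\varphi$ and $\tp$. All derivatives in \eqref{eq:deriv} are therefore nonnegative, and $\T=0$ when $h^-=0$. By \eqref{eq:cluster} and the GHS inequality,
\[
\langle\varphi_y\rangle\leq m_\emptyset(y)\leq\sum_xh_x^+\langle\sigma_x\sigma_y\rangle_0
\]
for every $h^-$. Integrating the last formula in \eqref{eq:deriv} gives \eqref{eq:linear}. Finally, the right-hand side of \eqref{eq:Flower} is equal to $F(a,b)-F(b,a)$.
\end{proof}

We will often \emph{freeze} a vertex by sending one of the fields $h^+_v$, $h^-_v$ to infinity while the other is zero. This can only increase $\T$. In the limit the vertex is removed, and it leaves on each neighbour a field of the same type, equal to the coupling constant.

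\section{Long edges and short edges}\label{sec:long}
In this section $V=(\Z/N\Z)^d$ with nearest-neighbour couplings $\beta\geq\beta_c$, where $\beta_c$ is the critical point of $\Z^d$. We assume that $h^++h^-=h$ is a positive constant. The law of $\sigma$ is then translation invariant, and we write $m=\langle\sigma_0\rangle$ and $G(x)=\langle\sigma_0\sigma_x\rangle$. Throughout the article, $c$ and $C$ denote positive constants that depend only on $d$, and $|x|$ is the supremum norm (on the torus, of the shortest representative). We want to compare
\[
\bar F(a)=\sum_{b\in V}F(b+a,b)\qquad\text{with}\qquad D=\sum_{(u,v):\,u\sim v}F(u,v)=\frac12\frac{\partial\T}{\partial\beta}.
\]
We begin with a crude bound, which will only be used to justify limits.

\begin{lemma}\label{lem:crude}
For all $a\in V$, we have $\bar F(a)\leq d\,|a|\,m^{-4}D$.
\end{lemma}

\begin{proof}
Let $\delta_{uv}=\langle\sigma_u\sigma_v\rangle-\langle\ts_u\ts_v\rangle=2F(u,v)+2F(v,u)$. An inequality of Lebowitz~\cite{Leb77} states that
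\[
\delta_{uv}\geq\big|\langle\sigma_u\sigma_b\rangle\langle\ts_v\ts_b\rangle-\langle\ts_u\ts_b\rangle\langle\sigma_v\sigma_b\rangle\big|.
\]
Since $G\geq m^2$, the function $x\mapsto\langle\ts_x\ts_b\rangle/\langle\sigma_x\sigma_b\rangle$, which equals one at $b$, changes by at most $m^{-4}\delta_{uv}$ along an edge $uv$. Hence $\delta_{b+a,b}$ is at most $m^{-4}$ times the sum of $\delta_{uv}$ over a path from $b$ to $b+a$. It remains to sum over the translates of a fixed shortest path.
\end{proof}

Fix $\beta'\in[\beta_c/2,\beta_c)$, and let $g(x,y)=g(y-x)$ be the two-point function of the zero-field model on $V$ with couplings $\beta'$. Let $g_S\leq g$ be the two-point function of this model on $V\setminus S$, extended by zero. Define
\[
\chi=\sum_xg(x),\qquad \B=\sum_xg(x)G(x),\qquad K=g*g+\chi g,
\]
where $*$ denotes convolution. For neighbouring $x$ and $x'$, the second Griffiths inequality gives $g(x')\geq g(x)\tanh\beta'$. Therefore $g$ and $K$ change by at most a constant factor along an edge.

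The next lemma says that the magnetization at a vertex cannot be much smaller than a suitable average of the magnetization around it.

\begin{lemma}[Second moment]\label{lem:second}
For $S\subseteq V$ and $u\in V$, let $X_S(u)=\sum_ag_S(u,a)\,m_S(a)$. Then
\[
X_S(u)^2\leq C\,\B\,m_S(u)\,(K*m_S)(u).
\]
\end{lemma}

\begin{proof}
We may assume that $u\notin S$. Here we use the classical integer-valued currents~\cite{Aiz}. Split each edge of $V\setminus S$ into two parallel edges with couplings $\beta'$ and $\beta-\beta'$, and represent the field $h^+$ by a ghost vertex $\gh$. Let $\mathsf G$ be the resulting graph, and let $\mathsf H$ be the subgraph formed by the edges of the first kind. Write $\W^{A,B}$ for the product weight on pairs consisting of a current $\n_1$ on $\mathsf G$ with sources $A$ and a current $\n_2$ on $\mathsf H$ with sources $B$, divided by the two sourceless partition functions. Connections always refer to $\n_1+\n_2$. The switching lemma for a graph and its subgraph~\cite[Lemma 2.2]{ADS} states that for any nonnegative function $\Psi$ of $\n_1+\n_2$,
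\begin{equation}\label{eq:S3}
\W^{A,\emptyset}\big[\Psi\,\mathbf 1\{x\lra y\text{ in }\mathsf H\}\big]=\W^{A\triangle xy,\,xy}[\Psi],
\end{equation}
where $xy$ stands for $\{x\}\triangle\{y\}$.

Let $Y$ be the number of vertices connected to $u$ in $\mathsf H$. The measure $\W^{u\gh,\emptyset}$ has mass $m_S(u)$, and by \eqref{eq:S3},
\[
\W^{u\gh,\emptyset}[Y]=X_S(u),\qquad \W^{u\gh,\emptyset}[Y^2]=\sum_{a,a'}\W^{a\gh,ua}[a'\lra u\text{ in }\mathsf H].
\]
By the Cauchy--Schwarz inequality it suffices to bound the last sum by $C\B\,(K*m_S)(u)$.

To this end we explore the backbone $\gamma$ of $\n_2$. Starting from $u$, we examine the unexplored edges at the current vertex in a fixed order, traverse the first odd one, and stop on reaching $a$. Let $\bar\gamma$ be the set of examined edges, and let $\rho(\gamma)$ be the normalized weight of the currents $\n_2$ with backbone $\gamma$. We need two standard properties (see~\cite{Aiz,AF}). Given $\gamma$, the restriction of $\n_2$ to $\mathsf H\setminus\bar\gamma$ is a sourceless current on this graph. Furthermore, the chain rule
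\[
\sum_{\gamma\ni q}\rho(\gamma)\leq g_S(u,q)\,g_S(q,a)
\]
holds for every vertex $q$.

Suppose that $a'\lra u$ in $\mathsf H$. Follow a connecting path from $a'$ up to the first vertex $p$ that belongs to $\gamma$ or has a neighbour in $\gamma$. Every edge of $\bar\gamma$ touches $\gamma$, and so $a'\lra p$ in $\mathsf H\setminus\bar\gamma$. Given $\gamma$ and $p$, the identity \eqref{eq:S3} for the subgraph $\mathsf H\setminus\bar\gamma$ shows that this event has weight at most $\rho(\gamma)\,g(p,a')\,\langle\sigma_a\sigma_p\sigma_{a'}\rangle_S^+$. We sum over $\gamma$ using the chain rule, and replace the vertex $q$ of $\gamma$ by the nearby vertex $p$ in the arguments of $g$. This yields
\[
\W^{u\gh,\emptyset}[Y^2]\leq C\sum_{p,a,a'}g(u,p)\,g(p,a)\,g(p,a')\,\langle\sigma_a\sigma_p\sigma_{a'}\rangle_S^+.
\]
The Lebowitz inequality~\cite{Leb74}, with the ghost as the fourth point, gives
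\[
\langle\sigma_a\sigma_p\sigma_{a'}\rangle_S^+\leq m_S(a)\,G(a'-p)+m_S(a')\,G(a-p)+m_S(p)\,G(a-a').
\]
Each of the first two terms contributes $\B\,(g*g*m_S)(u)$ to the sum above. The third contributes $(g*m_S)(u)\sum_x(g*g)(x)G(x)$. The Fourier transforms satisfy $0\leq\hat g\leq\chi$ and $\hat G\geq0$, and hence $\sum_x(g*g)(x)G(x)\leq\chi\B$. This finishes the proof.
\end{proof}

We can now prove the main inequality. We write $(f_1,f_2)=\sum_af_1(a)f_2(a)$.

\begin{proposition}[Long and short edges]\label{prop:main}
For every splitting $h=h^++h^-$ and every $\beta'$ as above,
\[
(g,\bar F)^2\leq C\,\B^3\,D\,(K,\bar F).
\]
\end{proposition}

\begin{proof}
For $a\notin S$ and $b\in S$, the Simon--Lieb inequality~\cite{Simon,Lieb}, in the form given in~\cite{DCT}, reads
\[
g(a,b)\leq\beta'\sum_{u\sim v:\ u\notin S,\ v\in S}g_S(a,u)\,g(v,b).
\]
Recall that $m_S$ vanishes on $S$, and that $\mu_b$ only charges sets containing $b$. By \eqref{eq:cluster} we therefore have
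\[
(g,\bar F)=\sum_{a,b}\sum_S\mu_b(S)\,g(a,b)\,m_S(a)\leq\beta'\sum_{u\sim v}\sum_bg(v,b)\sum_{S\ni v}\mu_b(S)\,X_S(u).
\]
Lemma~\ref{lem:second} and the Cauchy--Schwarz inequality give $(g,\bar F)^2\leq C\B\,\Sigma_1\Sigma_2$, where $\Sigma_1$ and $\Sigma_2$ are obtained from the last sum by replacing $X_S(u)$ with $m_S(u)$ and with $(K*m_S)(u)$ respectively. In both of them we use \eqref{eq:move} to move the source from $b$ to $v$. The sum over $b$ then produces the factor $\sum_bg(v,b)G(v-b)=\B$. We obtain
\[
\Sigma_1\leq\B\sum_{u\sim v}F(u,v)=\B D,\qquad
\Sigma_2\leq\B\sum_{u\sim v}\sum_aK(u-a)\,F(a,v)\leq C\,\B\,(K,\bar F).\qedhere
\]
\end{proof}

\begin{remark}
In the infinite volume limit $\B$ is the sum of $m^2\chi$ and a bubble diagram. It stays bounded for $d\geq5$ as long as $\chi$ is of order $1/m^2$, that is, as long as the auxiliary current does not travel much further than $1/m$. This is how the width of the interface enters the proof.
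\end{remark}

\section{The choice of scale}\label{sec:scale}
From now on $d\geq4$. In order to treat all these dimensions at once, we set
\[
\Gamma(x)=(1+|x|)^{2-d},\qquad
\ell(r)=\begin{cases}1&\text{if }d\geq5,\\ \log(e+r)&\text{if }d=4.\end{cases}
\]
Quantities defined on the torus will carry the subscript $N$, and the same letters without it will refer to $\Z^d$. We first collect the known results that we rely on.

For $h>0$ the Gibbs measure on $\Z^d$ is unique~\cite{FV}, and we denote its magnetization by $m(\beta,h)$. In particular $m_N\to m$ and $G_N\to G$. As $h\downarrow0$ this measure converges to the plus state $\langle\cdot\rangle_\beta^+$, and $m(\beta,h)$ decreases to $m^*(\beta)$. For $\beta'<\beta_c$ the functions $g_N$ converge to $g$, and they decay exponentially at a rate independent of $N$~\cite{ABF,DCT}. The susceptibility $\chi$ is continuous in $\beta'$ and diverges at $\beta_c$. By the infrared bound~\cite{FSS}, the Fourier transforms of $g$ and of $G-m^2$ take values between $0$ and $C|k|^{-2}$. Consequently
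\begin{equation}\label{eq:bubble}
\B\leq m^2\chi+C\int_{[-\pi,\pi]^d}\min\{\chi,|k|^{-2}\}\,|k|^{-2}\,dk\leq m^2\chi+C\ell(\chi).
\end{equation}

For every $\beta'\in[\beta_c/2,\beta_c)$ there is a length $L=L(\beta')\geq1$ such that
\begin{equation}\label{eq:twopoint}
c\,\ell(|x|)^{-1}\,\Gamma(x)\,\mathbf 1\{|x|\leq cL\}\leq g(x)\leq C\,\Gamma(x)\,e^{-c|x|/L}.
\end{equation}
Here $L$ is the sharp length of Duminil-Copin and Panis, and the lower bound is their theorem~\cite{DCP}. The upper bound follows from the pointwise infrared bound $g\leq C\Gamma$ (see~\cite[Sect.~5]{ADC}) by iterating the Simon--Lieb inequality on the scale $L$. Summing \eqref{eq:twopoint} gives
\begin{equation}\label{eq:chiL}
c\,L^2/\ell(L)\leq\chi\leq CL^2.
\end{equation}

Finally, for $0<t\leq\beta_c/2$ and $h>0$,
\begin{equation}\label{eq:exponents}
\chi(\beta_c-t)\leq Ct^{-1}\ell(1/t),\qquad m^*(\beta_c+t)\geq ct^{1/2},\qquad m(\beta_c,h)\leq Ch^{1/3}\ell(1/h)^C.
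\end{equation}
These bounds are proved in~\cite{Aiz,AG}, \cite{ABF} and~\cite{AF} respectively. The last one extends to lower temperatures:
\begin{equation}\label{eq:state}
m(\beta_c+t,h)\leq C\,(t^{1/2}+h^{1/3})\,\ell(1/t)^C.
\end{equation}
Indeed, the GHS inequality gives $\partial_\beta m_N\leq2d\,m_N\,\partial_hm_N$. Following a level line of $m_N$ and letting $N\to\infty$, we find that $m=m(\beta_c+t,h)$ satisfies $m\leq m(\beta_c,h+2d\,tm)$. If $m\geq t^{1/2}$, then \eqref{eq:exponents} implies $m^3\leq C(h+tm)\,\ell(1/t)^C$, and \eqref{eq:state} follows.

The kernel $K$ in Proposition~\ref{prop:main} reaches a little further than $g$. To handle this we choose $\beta'$ so that $\bar F$ does not grow too fast beyond the corresponding length.

\begin{proposition}\label{prop:scale}
Let $\beta\geq\beta_c$, $h>0$ and $m=m(\beta,h)$. For each $N$, choose any splitting $h=h^++h^-$ on the torus and any number $\alpha_N>0$. Then
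\[
\liminf_{N\to\infty}\alpha_ND_N\geq\frac{c\,m^2}{\ell(1/m)^{10}}\sum_{|a|\leq1/m}\Gamma(a)\liminf_{N\to\infty}\alpha_N\bar F_N(a).
\]
\end{proposition}

\begin{proof}
We may assume that the left-hand side is finite. By Lemma~\ref{lem:crude} we can write $\bar F_N=D_Nf_N$ with $0\leq f_N(a)\leq d|a|m_N^{-4}$. We pass to a subsequence along which $\alpha_ND_N$ converges to its lower limit and $f_N$ converges pointwise to a function $f$ on $\Z^d$. Put
\[
r_0=1/m,\qquad\Phi(r)=r^{-2}\sum_{|a|\leq r}\Gamma(a)f(a).
\]
It is enough to prove that $\Phi(r_0)\leq C\ell(r_0)^{10}$. Since $f_N$ grows at most linearly and $g_N$ decays exponentially, Proposition~\ref{prop:main} passes to the limit. Thus for every $\beta'\in[\beta_c/2,\beta_c)$,
\begin{equation}\label{eq:limit}
(g,f)^2\leq C\,\B^3\,(K,f).
\end{equation}

The function $r^{-8}\Phi(r)$ is bounded on $[r_0,\infty)$. Choose $r\geq r_0$ at which it is at least half of its supremum over this interval. Then
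\begin{equation}\label{eq:doubling}
\Phi(s)\leq2(s/r)^8\,\Phi(r)\qquad\text{for all }s\geq r_0.
\end{equation}
Next choose $\beta'$ so that $\chi=C_1r^2$, where $C_1$ is a large constant. We abbreviate $\ell=\ell(r)$ and $R=r\ell^{1/2}$. By \eqref{eq:chiL}, the lower bound in \eqref{eq:twopoint} applies to all $|x|\leq r$, and $L\leq CR$. Hence
\[
(g,f)\geq c\,\ell^{-1}r^2\,\Phi(r).
\]
Moreover $(g*g)(a)\leq2\chi\sup_{|y|\geq|a|/2}g(y)$, and so $K(a)\leq Cr^2\,\Gamma(a)\,e^{-c|a|/R}$. Together with \eqref{eq:doubling} this gives
\[
(K,f)\leq Cr^2\sum_{j\geq0}e^{-c2^j}(2^jR)^2\,\Phi(2^jR)\leq C\,\ell^5r^4\,\Phi(r).
\]
Finally, $\B\leq C\ell\,(r/r_0)^2$ by \eqref{eq:bubble}. Inserting the three estimates into \eqref{eq:limit}, we get $\Phi(r)\leq C\ell^{10}(r/r_0)^6$. We conclude from \eqref{eq:doubling} that
\[
\Phi(r_0)\leq C\,\ell(r)^{10}\,(r_0/r)^2\leq C\,\ell(r_0)^{10}.\qedhere
\]
\end{proof}

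\section{The surface tension}\label{sec:tension}
We call $x_d$ the \emph{height} of $x$. Consider the slab $\{1,\ldots,N\}^{d-1}\times\{-H,\ldots,H\}$ with couplings $\beta$. Let $h^+=\beta$ on the top layer, let $h^-=\beta$ on the bottom layer, and let both fields vanish elsewhere. Then $\sigma$ has plus boundary conditions above and below the slab, whereas $\ts$ has plus boundary conditions above and minus boundary conditions below. Write $\T_{N,H}$ for the twist free energy, and define
\[
\tau_H(\beta)=\lim_{N\to\infty}N^{1-d}\,\T_{N,H},\qquad\tau(\beta)=\lim_{H\to\infty}\tau_H(\beta).
\]
The first limit is a difference of two free energies of the infinite slab, and it does not depend on the lateral boundary conditions. The second limit is decreasing, as one sees by freezing layers. This is the usual surface tension in a coordinate direction, normalized as in \eqref{eq:classical} (see~\cite{BLP,MMR} for the equivalence of the definitions).

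Our main result is the following.

\begin{theorem}[The surface tension exponent]\label{thm:main}
Let $0<t\leq\beta_c/2$. If $d\geq5$, then
\[
c\,t^{3/2}\leq\tau(\beta_c+t)\leq C\,t^{3/2}.
\]
If $d=4$, then
\[
c\,t^{3/2}\,|\log t|^{-10}\leq\tau(\beta_c+t)\leq C\,t^{3/2}\,|\log t|^{C}.
\]
\end{theorem}

\begin{proof}[Proof of the lower bounds]
Fix $h>0$ and $\beta\geq\beta_c$, and let $m=m(\beta,h)$. On the torus of even side $N$, put $h^+=h\,\mathbf 1\{0\leq x_d<N/2\}$ and $h^-=h-h^+$. The magnetization $\langle\ts_x\rangle=M(x_d)$ depends only on the height. By the FKG inequality and the uniqueness of the Gibbs measure in a nonzero field, $M$ converges to $\pm m$ at heights within a bounded distance from $\pm N/4$. By \eqref{eq:Flower},
\[
\bar F_N(a)\geq\tfrac12\,m_N\,N^{d-1}\sum_{z\in\Z/N\Z}\big(M(z+a_d)-M(z)\big)_+ .
\]
There are $|a_d|$ disjoint progressions with step $a_d$ that lead from the vicinity of $-N/4$ to the vicinity of $N/4$. Telescoping along each of them, we get
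\[
\liminf_{N\to\infty}N^{1-d}\bar F_N(a)\geq m^2|a_d|.
\]
Since $\sum_{|a|\leq r}\Gamma(a)|a_d|\geq cr^3$ for $r\geq1$, Proposition~\ref{prop:scale} (whose proof applies equally along even $N$) gives
\begin{equation}\label{eq:newLP}
\liminf_{N\to\infty}N^{1-d}\,\frac{\partial\T_N}{\partial\beta}\geq c\,\psi(m),\qquad\text{where }\psi(m)=m\,\ell(1/m)^{-10}.
\end{equation}
The function $\psi$ is increasing, $m\geq m^*(\beta)$, and $\T_N\geq0$. By Fatou's lemma and \eqref{eq:exponents}, at $\beta=\beta_c+t$ we therefore have
\[
\liminf_{N\to\infty}N^{1-d}\,\T_N\geq c\int_0^t\psi\big(m^*(\beta_c+s)\big)\,ds\geq c\,t^{3/2}\,\ell(1/t)^{-10}.
\]

On the other hand, freeze all layers of the torus at distance more than $H$ from the heights $0$ and $N/2$. This increases $\T_N$ and splits the system into two slabs as in the definition of $\tau_H$. Removing the field $h$ from these slabs changes the twist free energy by at most $CHhN^{d-1}$. Hence
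\[
2\tau_H(\beta_c+t)+CHh\geq c\,t^{3/2}\,\ell(1/t)^{-10}.
\]
We let first $h\downarrow0$ and then $H\to\infty$.
\end{proof}

\begin{proof}[Proof of the upper bounds]
Let $\beta=\beta_c+t$. By \eqref{eq:state}, there is a constant $C_2$ and a number $\kappa\leq C_2\,t^{1/2}\ell(1/t)^{C_2}$ such that
\begin{equation}\label{eq:kappa}
2d\,m(\beta,4t\kappa)<\kappa.
\end{equation}
Start from the slab defining $\T_{N,2H}$, with free lateral boundary conditions. Let $V^+$ and $V^-$ be its sets of vertices with heights in $[0,H]$ and in $[-H,0]$ respectively. They overlap in the layer of height zero. For $s\in[0,2t]$ we modify the model in two ways. We lower the coupling to $\beta-s$ on all edges inside $V^+\cup V^-$, and we add $\kappa s$ to the field $h^\pm$ on $V^\pm$. Let $\T(s)$ be the resulting twist free energy.

The field acting on $\sigma$ is at most $4t\kappa$, except on the two extreme layers. For $x\in V^+\cup V^-$, the magnetization $\langle\sigma_x\rangle$ is thus at most that at the centre of a box of radius $H-1$ with plus boundary conditions and parameters $(\beta,4t\kappa)$. By \eqref{eq:kappa}, for all large $H$ we have $\langle\sigma_x\rangle\leq\kappa/2d$, uniformly in $N$ and $s$. Every modified edge $uv$ lies inside $V^+$ or inside $V^-$. By \eqref{eq:Fupper},
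\[
F(u,v)+F(v,u)\leq\frac{\kappa}{2d}\times
\begin{cases}\langle\tp_u\rangle+\langle\tp_v\rangle&\text{if }u,v\in V^+,\\ \langle\varphi_u\rangle+\langle\varphi_v\rangle&\text{if }u,v\in V^-.\end{cases}
\]
Each vertex has at most $2d$ neighbours, and so \eqref{eq:deriv} yields
\[
\T'(s)=2\kappa\sum_{v\in V^+}\langle\tp_v\rangle+2\kappa\sum_{v\in V^-}\langle\varphi_v\rangle-2\sum_{uv}\big(F(u,v)+F(v,u)\big)\geq0,
\]
where the last sum runs over the modified edges. In particular $\T_{N,2H}\leq\T(2t)$.

At $s=2t$ we freeze all vertices outside $V^+\cup V^-$. What remains is a slab with couplings $\beta_c-t$, with fields $h^\pm=2t\kappa$ on $V^\pm$, and with additional fields $\beta$ on the layers of height $\pm H$. Let $g$ be the two-point function on $\Z^d$ at $\beta'=\beta_c-t$. By \eqref{eq:linear} and the Griffiths inequality,
\[
\tau_{2H}(\beta)\leq2(2t\kappa)^2\sum_x(1+|x_d|)\,g(x)+C\sum_{|x_d|\geq H}g(x).
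\]
The second term vanishes as $H\to\infty$. By \eqref{eq:twopoint} the first sum is at most $CL^3$, and $L\leq Ct^{-1/2}\ell(1/t)$ by \eqref{eq:chiL} and \eqref{eq:exponents}. Altogether,
\[
\tau(\beta)\leq C\,t^2\kappa^2\,t^{-3/2}\,\ell(1/t)^3\leq C\,t^{3/2}\,\ell(1/t)^C.\qedhere
\]
\end{proof}

The surface tension $\tau(\beta,\vec n)$ of an interface with unit normal $\vec n$ extends to a convex homogeneous function on $\mathbb R^d$~\cite{MMR}. By the symmetries of the lattice it therefore lies between $\tau(\beta)\max_i|n_i|$ and $\tau(\beta)\sum_i|n_i|$. This gives the following.

\begin{corollary}
The bounds of Theorem~\ref{thm:main} hold for $\tau(\beta_c+t,\vec n)$, uniformly in the direction $\vec n$.
\end{corollary}

\begin{remark}
The correlation length exponent on the high temperature side is $\nu=1/2$ for $d\geq4$~\cite{DCP}. With this value, Theorem~\ref{thm:main} shows that Widom's hyperscaling relation $\mu=(d-1)\nu$ holds for $d=4$ and fails for $d\geq5$. Our powers of the logarithm in dimension four are not meant to be sharp.
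\end{remark}

\section{Truncated correlations}\label{sec:trunc}
In the last section we apply Proposition~\ref{prop:scale} with an infinitesimal field $h^-$ at a single vertex. We write $\langle\sigma_0;\sigma_x\rangle=\langle\sigma_0\sigma_x\rangle-\langle\sigma_0\rangle\langle\sigma_x\rangle$. The infrared bound says that the sum of these correlations over a box of radius $R$ is at most $CR^2$. The next result shows that, for typical $\beta$, this growth breaks down beyond the mean-field length $(\beta-\beta_c)^{-1/2}$.

\begin{theorem}\label{thm:trunc}
Let $d\geq5$, $0<t\leq\beta_c/4$ and $R\geq t^{-1/2}$. Then
\[
\frac1t\int_{\beta_c+t}^{\beta_c+2t}\ \sum_{x:\,|x_d|\leq R}\langle\sigma_0;\sigma_x\rangle_\beta^+\,d\beta\leq C\,R\,t^{-1/2}.
\]
\end{theorem}

\begin{proof}
Fix $h>0$ and $\beta\in[\beta_c+t,\beta_c+2t]$, and let $m=m(\beta,h)$. Denote by $s_N(z)$ the sum of $\langle\sigma_0;\sigma_x\rangle$ over the layer of height $z$ of the torus, and by $s(z)$ the same sum in $\Z^d$. Take $h^-=\varepsilon\mathbf 1_{\{0\}}$ and $h^+=h-h^-$, so that the field of $\ts$ is lowered by $2\varepsilon$ at the origin. As $\varepsilon\downarrow0$ with $N$ fixed, we have
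\[
D_N=\varepsilon\,\partial_\beta m_N+O(\varepsilon^2),\qquad\langle\ts_x\rangle=m_N-2\varepsilon\langle\sigma_0;\sigma_x\rangle+O(\varepsilon^2).
\]
By \eqref{eq:Flower} it follows that
\[
\bar F_N(a)\geq\varepsilon\,m_N\sum_{z\in\Z/N\Z}\big(s_N(z)-s_N(z+a_d)\big)_++O(\varepsilon^2).
\]
We choose $\varepsilon=\varepsilon_N$ so small that both error terms are $o(\varepsilon_N)$ as $N\to\infty$.

Let $I$ be an interval of $|a_d|\geq1$ consecutive heights. The GHS inequality gives $\sum_zs_N(z)\leq1/h$. Hence one of the disjoint translates $I+ja_d$, $1\leq j<\lfloor N/|a_d|\rfloor$, carries a part of this sum that tends to zero with $N$. Telescoping from $I$ to this translate and using Fatou's lemma, we get
\[
\liminf_{N\to\infty}\varepsilon_N^{-1}\bar F_N(a)\geq m\sum_{z\in I}s(z).
\]
We use this for those $a$ with $1/(2m)\leq|a_d|\leq|a|\leq1/m$. Their total weight $\sum\Gamma(a)$ is at least $cm^{-2}$. Since $Rm\geq c$ by \eqref{eq:exponents}, the interval $[-R,R]$ is covered by at most $CRm$ intervals of $|a_d|$ heights. Proposition~\ref{prop:scale} with $\alpha_N=1/\varepsilon_N$ therefore yields
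\[
\liminf_{N\to\infty}\partial_\beta m_N\geq\frac cR\sum_{|z|\leq R}s(z).
\]
We integrate over $\beta$ and then let $h\downarrow0$, applying Fatou's lemma at both steps. This bounds the integral in the statement by $CR\,m^*(\beta_c+2t)$, which is at most $CR\,t^{1/2}$ by \eqref{eq:state}.
\end{proof}

For $R=t^{-1/2}$ the right-hand side in Theorem~\ref{thm:trunc} is $C/t$, which is the mean-field order of the susceptibility. We do not know how to remove the average over $\beta$, or the restriction to a slab, by this method.

\end{document}
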